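# The Etingof–Schedler conjecture on Poisson traces: counterexamples, and a proof in type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** Etingof and Schedler conjectured that the zeroth Poisson homology of an affine variety with a symplectic resolution has the dimension of the middle cohomology of the resolution. We disprove this conjecture and its two stronger forms. It fails for an eight-dimensional normal cone, and for infinitely many Nakajima quiver varieties of every wild quiver without loops. In the other direction, we prove its strongest form for the quiver varieties of finite and affine type A, which include the Uhlenbeck spaces of instantons.

## 1. Introduction

All varieties are complex. For an affine Poisson variety $X$ put
$$HP_0(X)=\mathcal O(X)/\{\mathcal O(X),\mathcal O(X)\}.$$
Alev and Lambre [AL] computed this space for Kleinian singularities. Its dimension is the second Betti number of the minimal resolution, and it matches the zeroth Hochschild homology of a quantization. Fresse [F] then studied Poisson structures on all complete intersections with isolated singularities. He reduced their operadic Poisson homology to Hochschild homology in high degrees and to Koszul–Brylinski homology in low degrees. This leaves the question of what the low-degree groups of a singular variety count. The main proposed answer is the following.

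**Conjecture** (Etingof–Schedler [ES3, Conj. 1.3.1], [ES4, Conj. 6.1]). *Let $\rho:\tilde X\to X$ be a symplectic resolution of an irreducible affine Poisson variety. Then*

* (a) $HP_0(X)\cong H^{\dim X}(\tilde X)$;
* (b) $HP^{DR}_i(X)\cong H^{\dim X-i}(\tilde X)$ *for all $i$;*
* (c) $M(X)\cong\rho_+\Omega_{\tilde X}$.

The D-module $M(X)$ and its homology $HP_*^{DR}(X)$ are recalled in §2. One has (c)⇒(b)⇒(a). We write $b(\tilde X)=\dim H^{\dim X}(\tilde X)$.

**Previous results.** The conjecture is known for:

* symmetric powers of symplectic surfaces and of Kleinian singularities [ES3];
* nilpotent cones and their Slodowy slices [ES2, ES3];
* hypertoric varieties [P, PS].

Proudfoot and Schedler [PS] reduced (c), for cones, to (a) for all transverse slices. The survey [ES4] singles out Nakajima quiver varieties as the notable open case. To my knowledge no counterexample was known.

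**New results.**

**Theorem A.** *For every $n\ge2$ there is a normal affine Poisson cone $X$ of dimension $2n^2$, finite over the nilpotent cone of $\mathfrak{sp}_{2n}$, with a projective symplectic resolution $\tilde X$ such that*
$$HP_0(X)=\mathbb C,\qquad H^{\dim X}(\tilde X)=0 .$$
*Hence (a), (b) and (c) are all false.*

The conjecture also fails systematically for quiver varieties, although their central fibres are Lagrangian. Let $X(v,w)$ be the affine quiver variety of a quiver $Q$ at parameter zero, and let $\tilde X(v,w)$ be the smooth one. Put $\lambda=\sum w_i\Lambda_i$, identify $v$ with $\sum v_i\alpha_i$, and let $L(\lambda)$ be the integrable module of highest weight $\lambda$. Call $(v,w)$ *regular* if $X(v,w)$ contains a simple representation. In that case $\tilde X(v,w)\to X(v,w)$ is a symplectic resolution.

**Theorem B.** *Let $Q$ have no loops and let $(v,w)$ be regular. Suppose that $\lambda-v+2\beta$ is a weight of $L(\lambda)$ for some indivisible positive root $\beta$ with $(\beta,\beta)<0$. Then*
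$$\dim HP_0(X(v,w))>b(\tilde X(v,w)).$$
*If $Q$ is connected and neither Dynkin nor extended Dynkin, there is a $\beta$ for which these hypotheses hold whenever $v\ge2\beta$ and $w\ge2v$.*

For these varieties the Alev–Lambre comparison with Hochschild homology fails too (Corollary 3).

The next theorem bounds the failure. A resolution is *conical* if $\mathbb C^\times$ acts on $\tilde X$, gives the symplectic form positive weight, and grades $\mathcal O(X)$ nonnegatively with $\mathcal O(X)_0=\mathbb C$.

**Theorem C.** *Let $\tilde X\to X$ be a conical projective symplectic resolution with $X$ normal. Let a torus $T$ act on $\tilde X$ in a Hamiltonian way, commuting with $\mathbb C^\times$, with finitely many fixed points. Let $B(X)$ be the quotient of $\mathcal O(X)$ by the ideal generated by the functions of nonzero $T$-weight. Then*
$$0\le \dim HP_0(X)-b(\tilde X)\le\dim B(X)-|\tilde X^T| .$$

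**Theorem D.** *Let $Q$ be of finite or affine type A, let $w\neq0$, and let $\lambda-v$ be dominant. The Jordan quiver is allowed, with no condition on $v$. Then (a), (b) and (c) hold for $\tilde X(v,w)\to X(v,w)$.*

Dominance is the usual normalization. By the reflection isomorphisms, every nonempty smooth quiver variety of these types has the same affinization as a dominant one [BL, §2.1].

Theorems B and D decide, for each connected quiver without loops outside finite and affine types D and E, whether the conjecture holds for all its quiver varieties. I do not settle types D and E.

## 2. The D-module $M(X)$

Embed $X$ in an affine space $\mathbb A$, and let $D$ be the ring of differential operators on $\mathbb A$. The right $D$-module $M(X)$ of [ES1] is the quotient of $D$ by the right ideal generated by the equations of $X$ and by the vector fields that restrict to Hamiltonian fields on $X$.

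For a right $D$-module $E$ put $H_i(E)=\operatorname{Tor}_i^D(E,\mathcal O(\mathbb A))$. By definition $HP_i^{DR}(X)=H_i(M(X))$, and $H_0(M(X))=HP_0(X)$. If $X$ is smooth and symplectic, then $M(X)=\Omega_X$, so $HP_0(X)=H^{\dim X}(X)$.

Now let $X$ be normal, with a projective symplectic resolution $\rho$. Then $M(X)$ is holonomic and $HP_0(X)$ is finite-dimensional [ES1]. Since $\rho$ is semismall, $\mathcal T=\rho_+\Omega_{\tilde X}$ is a semisimple holonomic module. It satisfies $H_i(\mathcal T)=H^{\dim X-i}(\tilde X)$. We use two results of Proudfoot and Schedler.

**(PS1)** [PS, Prop. 2.1, Cor. 3.6]. *$M(X)$ has a quotient $M_0$ whose semisimplification is $\mathcal T$. If $\rho$ is conical, then $M_0\cong\mathcal T$.*

**(PS2)** [PS, Thm. 4.1]. *Let $\rho$ be conical. Suppose that for every symplectic leaf $S$, the formal transverse slice $X_S$ at a point $s\in S$ satisfies $\dim HP_0(X_S)=\dim H^{\operatorname{codim}S}(\rho^{-1}(s))$. Then $M(X)\cong\mathcal T$.*

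**Lemma 1.** *Let $E$ be a simple holonomic module with $\dim\operatorname{Hom}(M(X),E)\ge[\mathcal T:E]+e$. Then $M(X)$ surjects onto $M_0\oplus E^{\oplus e}$.*

*Proof.* Let $K$ be the kernel of $M(X)\to M_0$. The kernel of the restriction $\operatorname{Hom}(M(X),E)\to\operatorname{Hom}(K,E)$ is $\operatorname{Hom}(M_0,E)$, which has dimension at most $[\mathcal T:E]$. So there are $e$ maps $M(X)\to E$ that are linearly independent on $K$. Since $E$ is simple and $\operatorname{End}E=\mathbb C$, they map $K$ onto $E^{\oplus e}$. ∎

## 3. Proof of Theorem A

The resolution used here appears in Namikawa's work on covers of nilpotent orbits [Nam].

Let $G=Sp_{2n}$, and let $P$ be the stabilizer of an isotropic flag $F_1\subset\dots\subset F_{n-1}$ with $\dim F_i=i$. Its Levi factor is $GL_1^{n-1}\times SL_2$, and $\dim G/P=n^2-1$. The plane $U=F_{n-1}^\perp/F_{n-1}$ is a symplectic $P$-module, with a quadratic moment map $m:U\to\mathfrak p^*$. Put
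$$Z=\{(\xi,u)\in\mathfrak g^*\times U:\ \xi|_{\mathfrak p}=m(u)\},\qquad\tilde X=G\times^PZ .$$
This is the Hamiltonian reduction of $T^*G\times U$ by a free action of $P$. So $\tilde X$ is smooth, connected and symplectic, of dimension $2n^2$.

The map $m$ is the double cover of the nilpotent cone of $\mathfrak{sl}_2$. Hence $[g,\xi,u]\mapsto(gP,g\xi)$ is a finite map $\tilde X\to G/P\times\mathfrak g^*$. The moment map $\tilde X\to\mathfrak g^*$ is therefore projective. Its image is the nilpotent cone, which also has dimension $2n^2$. By Stein factorization, $X=\operatorname{Spec}\mathcal O(\tilde X)$ is normal and finite over the nilpotent cone, and $\tilde X\to X$ is a projective symplectic resolution.

The action $t\cdot(\xi,u)=(t^2\xi,tu)$ gives the symplectic form weight $2$ and retracts $\tilde X$ onto $G/P$. The real dimension of $G/P$ is $2n^2-2$, so $H^{2n^2}(\tilde X)=0$.

For the resulting grading, $\mathcal O(X)_0=\mathbb C$ and $\mathcal O(X)_1=\operatorname{Ind}_P^GU^*$. If the latter were nonzero, the simple $P$-module $U^*$ would be a quotient of a simple $G$-module, by Frobenius reciprocity. Its lowest weight $-\varepsilon_n$ would then be antidominant, which is false for $n\ge2$. So $\mathcal O(X)_1=0$. The bracket has degree $-2$, and therefore
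$$\{\mathcal O(X),\mathcal O(X)\}\subset\mathcal O(X)_{\ge2}.$$
Thus the class of $1$ in $HP_0(X)$ is nonzero.

Finally, $X$ has an open $G$-orbit, so $\mathcal O(X)^G=\mathbb C$. Every nontrivial isotypic component of $\mathcal O(X)$ lies in $\{\mathfrak g,\mathcal O(X)\}$. Hence $HP_0(X)=\mathbb C$. ∎

## 4. Wild quivers: proof of Theorem B

### Background

Add to $Q$ a vertex $\infty$ with $w_i$ arrows to each vertex $i$. Let $d=(1,v)$, with the $1$ at $\infty$. Let $(\,,)$ be the Cartan form of the enlarged quiver, and put $p(e)=1-(e,e)/2$.

Extend a parameter $\zeta\in\mathbb C^{Q_0}$ by $\zeta_\infty=-\zeta\cdot v$, and let $\Pi^\zeta$ be the deformed preprojective algebra. Let $X_\zeta(e)$ be the affine variety of semisimple $\Pi^\zeta$-modules of dimension $e$. If $e_\infty=1$, call a module *stable* if it is generated by its component at $\infty$, and let $\tilde X_\zeta(e)$ be the smooth symplectic variety of stable modules. Thus $X(v,w)=X_0(d)$ and $\tilde X(v,w)=\tilde X_0(d)$.

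We use the following standard facts.

1. If $(v,w)$ is regular, then for every $\zeta$ the fibre of the moment map in dimension $d$ is a reduced irreducible complete intersection. The variety $X_\zeta(d)$ is normal of dimension $2p(d)$, and $\tilde X_\zeta(d)\to X_\zeta(d)$ is a projective symplectic resolution [CB1, CB2]. The symplectic leaves are the strata by representation type [BS].
2. The variety $\tilde X_\zeta(1,v')$ is connected or empty. Its cohomology is independent of $\zeta$ and vanishes in odd degrees. Its middle cohomology has dimension $\dim L(\lambda)_{\lambda-v'}$, which is positive exactly when the variety is nonempty [N1, N2, N3, CB1].
3. If $\beta$ is an indivisible positive root and $\zeta$ is generic subject to $\zeta\cdot\beta=0$, then $X_\zeta(\beta)$ is smooth and connected of dimension $2p(\beta)$. Its middle Betti number is the multiplicity of $\beta$ [CBV].
4. Finite-dimensional $\Pi^\zeta$-modules satisfy [CBK]
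$$\dim\operatorname{Ext}^1(E,E')=\dim\operatorname{Hom}(E,E')+\dim\operatorname{Hom}(E',E)-(\dim E,\dim E').$$

We will deform $X(v,w)$ to a variety with a closed leaf that carries Poisson traces but contributes no summand to $\mathcal T$.

### Step 1: a closed leaf

Choose $\zeta$ so that $\{e\in\mathbb Z^{Q_0}:\zeta\cdot e=0\}=\mathbb Z\beta$. Every $\Pi^\zeta$-module of dimension at most $d$ then has dimension $j\beta$ or $d-j\beta$ for some $j$.

By the hypothesis and fact 2, there is a module of dimension $d-2\beta$. Let $k\ge2$ be maximal such that there is a module of dimension $\gamma=d-k\beta$. All modules of dimension $\gamma$ or $\beta$ are simple. In particular $X_\zeta(\gamma)=\tilde X_\zeta(\gamma)$.

Put $Y=X_\zeta(d)$, with resolution $\rho:\tilde Y\to Y$. The direct sum map
$$X_\zeta(\gamma)\times X_\zeta(\beta)\longrightarrow Y,\qquad(A,U)\longmapsto A\oplus U^{\oplus k},$$
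is finite and is a bijection onto a stratum. It is therefore an isomorphism onto a closed symplectic leaf $S$. By facts 2 and 3 and the Künneth formula,
$$H^{\dim S}(S)\ne0. \tag{1}$$
Put $g=p(\beta)\ge2$ and $r=-(\gamma,\beta)$. Then
$$\tfrac12\operatorname{codim}S=p(d)-p(\gamma)-p(\beta)=kr+(g-1)k^2-g. \tag{2}$$

### Step 2: the fibres over $S$

**Lemma 2.** *For $s\in S$ we have $2\dim\rho^{-1}(s)<\operatorname{codim}S$.*

*Proof.* We use a parameter count of the kind in [CB2]. Write $s=A\oplus U^{\oplus k}$.

Let $E$ be a stable module whose composition factors are $A$ and copies of $U$. Every proper submodule of $E$ vanishes at $\infty$. Hence $\operatorname{Hom}(E,U)=0$, and if $E\neq A$ the socle of $E$ is a sum of copies of $U$. Nonzero quotients of $E$ are stable.

Starting from $E\in\rho^{-1}(s)$ and dividing repeatedly by the socle, we get
$$E=E_h\twoheadrightarrow E_{h-1}\twoheadrightarrow\dots\twoheadrightarrow E_0=A,\qquad\ker(E_j\to E_{j-1})=U^{\oplus m_j}.$$
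Here $m_j=\dim\operatorname{Hom}(U,E_j)$, so $m_0=0$, and $\sum m_j=k$.

Because $\operatorname{Hom}(E_j,U)=0$, the module $E_j$ is determined by $E_{j-1}$ and an $m_j$-dimensional subspace of $\operatorname{Ext}^1(E_{j-1},U)$. By fact 4, that space has dimension
$$n_j=m_{j-1}+r+(2g-2)(m_1+\dots+m_{j-1}).$$
For a fixed sequence $(m_j)$, the possible modules $E_j$ form a constructible set. The fibres of the constructible map $E_j\mapsto E_{j-1}$ have dimension at most that of a Grassmannian, $m_j(n_j-m_j)$. So the corresponding part of $\rho^{-1}(s)$ has dimension at most
$$\sum_jm_j(n_j-m_j)=kr+(g-1)k^2-g\sum_jm_j^2+\sum_jm_jm_{j-1}.$$
Now $\sum m_jm_{j-1}<\sum m_j^2$ and $\sum m_j^2\ge k\ge2$. Hence the sum of the last two terms is less than $-2(g-1)\le-g$. The lemma follows from (2). ∎

### Step 3: counting traces

Let $\mathcal T=\rho_+\Omega_{\tilde Y}$. If the simple module $\Omega_S$ were a summand of $\mathcal T$, proper base change would give $H^{\operatorname{codim}S}(\rho^{-1}(s))\ne0$. Lemma 2 excludes this.

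On the other hand, $S$ is a closed Poisson subvariety, so $M(Y)$ surjects onto $M(S)=\Omega_S$. By Lemma 1, $M(Y)$ surjects onto $M_0\oplus\Omega_S$.

By fact 2, $H_1(\mathcal T)=0$. So $H_1$ vanishes on every composition factor of $M_0$, and $\dim H_0(M_0)=\dim H_0(\mathcal T)=b(\tilde Y)$. Since $H_0$ is right exact, (1) gives
$$\dim HP_0(Y)\ge b(\tilde Y)+\dim H^{\dim S}(S)>b(\tilde Y)=b(\tilde X(v,w)).$$

Filter $\mathcal O(Y)$ by polynomial degree. The bracket lowers this filtration by $2$. Since the zero fibre of the moment map is reduced, there is a surjection of Poisson algebras $\mathcal O(X(v,w))\to\operatorname{gr}\mathcal O(Y)$. Therefore $\dim HP_0(X(v,w))\ge\dim HP_0(Y)$. This proves the first assertion of Theorem B.

### Step 4: every wild quiver occurs

If $Q$ is connected and wild, there is a positive integer vector $\beta$ with $(\beta,\alpha_i)<0$ for all $i$. We may take it indivisible, and it is a root [K, Thms. 4.3 and 5.4].

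Let $v\ge2\beta$ and $w\ge2v$. Let the arrows of the double of $Q$ act by zero. At each vertex choose an injection $V_i\to W_i$ and a surjection $W_i\to V_i$ whose composite $V_i\to V_i$ is zero. This is a simple $\Pi^0$-module, so $(v,w)$ is regular. The same construction shows that $\tilde X(v-2\beta,w)$ is nonempty, so $\lambda-v+2\beta$ is a weight. ∎

**Example.** Take two vertices joined by three arrows, with $v=(2,2)$, $w=(1,0)$ and $\beta=(1,1)$. This pair is regular by [CB1, Thms. 1.2 and 8.1]. Here $\dim X=12$ and $b(\tilde X)=2$, but $\dim HP_0(X)\ge3$.

**Corollary 3.** *In the setting of Theorem B, let $\mathcal A_\zeta$ be the filtered quantization of $X=X(v,w)$ given by quantum Hamiltonian reduction. For generic $\zeta$, $\dim HH_0(\mathcal A_\zeta)<\dim HP_0(X)$.*

*Proof.* The moment map is flat by fact 1. So the reductions form a graded algebra $\mathcal A$ that is free over $\mathbb C[\hbar,\zeta]$. Consider the graded module $\mathcal A/\hbar^{-1}[\mathcal A,\mathcal A]$. Its fibre at $(0,\zeta)$ is $HP_0(X_\zeta(d))$, and its fibre at $(1,\zeta)$ is $HH_0(\mathcal A_\zeta)$. It is finitely generated by the graded Nakayama lemma.

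For generic $\zeta$ we have $X_\zeta(d)=\tilde X_\zeta(d)$, so the fibre at $(0,\zeta)$ has dimension $b(\tilde X)$. By semicontinuity and homogeneity, $\dim HH_0(\mathcal A_\zeta)\le b(\tilde X)$ for generic $\zeta$. ∎

## 5. Proof of Theorem C

Replace $T$ by a generic one-parameter subgroup. This changes neither $B(X)$ nor the fixed points. Let $h\in\mathcal O(X)$ be its Hamiltonian, normalized to vanish at the vertex, so that $\{h,f\}=kf$ when $f$ has $T$-weight $k$. The function $h$ is homogeneous of the same degree $l>0$ as the symplectic form.

Extend $h$ to $\mathbb A$ and define the twisted homology
$$\Phi_i(E)=\operatorname{Tor}_i^D(E,\mathcal O(\mathbb A)e^h).$$
We evaluate the right exact functor $\Phi_0$ on three modules.

**The module $M(X)$.** The space $\Phi_0(M(X))$ is the quotient of $\mathcal O(X)$ by the span of the elements
$$\{f,f'\}+f'\{f,h\}=\{f,f'\}-kff',$$
where $f$ has $T$-weight $k$. For homogeneous $f,f'$ and $k\ne0$, the top-degree term is $-kff'$. Hence
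$$\dim\Phi_0(M(X))\le\dim B(X).$$

**The module $\mathcal T$.** By the projection formula,
$$\Phi_i(\mathcal T)=\mathbb H^{\dim X-i}\big(\tilde X,(\Omega^\bullet,d+dh\wedge)\big).$$
Compute this with the Čech complex of a finite $\mathbb C^\times$-stable affine cover. Let $F_m$ be the subcomplex spanned by cochains of $q$-forms of conical weight at most $m+ql$, for all $q$.

This filtration is exhaustive. The subcomplex $F_m$ is acyclic for $m\ll0$, because each $H^j(\tilde X,\Omega^q)$ is a finitely generated graded $\mathcal O(X)$-module. The associated graded complex computes the hypercohomology of $(\Omega^\bullet,dh\wedge)$.

The zero scheme of $dh$ is the reduced finite set $\tilde X^T$. So this Koszul complex has hypercohomology only in degree $\dim X$, of dimension $|\tilde X^T|$. The same then holds for the filtered complex, and
$$\dim\Phi_0(\mathcal T)=|\tilde X^T|.$$

**The delta module $\delta$ at the vertex.** We have $\Phi_0(\delta)=\mathbb C$.

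A homomorphism $M(X)\to\delta$ is a functional on $HP_0(X)$ that kills a power of the maximal ideal of the vertex. Since $HP_0(X)$ is graded and finite-dimensional, $\operatorname{Hom}(M(X),\delta)=HP_0(X)^*$. By semismallness and the conical retraction,
$$[\mathcal T:\delta]=\dim H^{\dim X}(\rho^{-1}(0))=b(\tilde X).$$

Put $e=\dim HP_0(X)-b(\tilde X)$. By (PS1), $M(X)$ surjects onto $\mathcal T$, so $e\ge0$. By Lemma 1 it surjects onto $\mathcal T\oplus\delta^{\oplus e}$. Applying $\Phi_0$ gives $\dim B(X)\ge|\tilde X^T|+e$. ∎

## 6. Type A: proof of Theorem D

A quiver of finite type A becomes cyclic after adding one vertex with $v_i=w_i=0$, and this preserves dominance. So let $Q$ be cyclic, with vertex set $\mathbb Z/\ell$ and $\ell\ge1$. By dominance, $\tilde X=\tilde X(v,w)$ is a conical symplectic resolution of the normal variety $X=X(v,w)$ [BL, §2.1].

Let $V=\bigoplus V_a$, with projections $e_a$; we call $a$ the colour. Let $N=\sum w_a$, and let $a_1,\dots,a_N$ be integers representing the colours of the framing lines. A representation consists of endomorphisms $x,y$ of $V$ of degrees $+1,-1$, vectors $i_k\in V_{a_k}$ and covectors $j_k\in V_{a_k}^*$, subject to
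$$yx-xy=\sum_ki_kj_k. \tag{3}$$

The torus $T=(\mathbb C^\times)^{N+1}$ acts by $(x,y,i_k,j_k)\mapsto(tx,t^{-1}y,t_ki_k,t_k^{-1}j_k)$. Its fixed points on $\tilde X$ are the $N$-tuples of Young diagrams with $v_a$ boxes of colour $a$ in total. Here a box of the $k$-th diagram has colour $a_k$ plus its content (see [NY], and take $\mathbb Z/\ell$-fixed loci).

**Proposition 4.** $\dim B(X)\le|\tilde X^T|$.

Since $X$ is also a Coulomb branch [NT], this bound is a numerical form of Hikita's conjecture [H]. That conjecture is known in finite type [KTWWY] and has recently been announced for all quivers [O], so I claim no novelty for the bound itself. The direct proof below makes Theorem D independent of those results. It uses a determinant modelled on Wilson's formula for tau functions [W].

Write $B=B(X)$, and grade it by giving $x,y,i_k,j_k$ degree $\frac12$. By classical invariant theory, $B$ is generated by the functions $\operatorname{tr}(e_au)$ and $j_kui_k$, where $u$ is a word with equally many letters $x$ and $y$. These functions vanish in $B$ for all other words, and so does $j_kui_{k'}$ for $k\ne k'$.

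### Step 1: generators

Put $\sigma^k_{pq}=(-1)^qj_kx^qy^{p+q}x^pi_k\in B$. Expand $[y^{p+q+1},x]$ by (3) and place the result between $j_kx^q$ and $x^pi_k$. Only one term survives in $B$, and we get
$$\sigma^k_{p+1,q}+\sigma^k_{p,q+1}=\sigma^k_{p0}\,\sigma^k_{0q}.$$
This is the Pieri rule for the hook Schur functions $s_{(p|q)}$, and it determines all the $\sigma^k_{pq}$ from the $\sigma^k_{p0}$. So there is a graded homomorphism $\varphi_k$ from the ring of symmetric functions to $B$ with
$$\varphi_k(s_{(p|q)})=\sigma^k_{pq}.$$
Its image contains every $j_kui_k$. Indeed, by (3), exchanging adjacent letters of $u$ changes this function by a product of two shorter ones.

For an $N$-tuple of partitions $\pi$ put $s_\pi=\prod_k\varphi_k(s_{\pi^k})$. Let $I_n$ be the ideal generated by the $s_\pi$ with $|\pi|\ge n$, so $I_0=B$ and $I_1I_n\subset I_{n+1}$.

Modulo $I_1$, the letters $x$ and $y$ commute inside traces. By cyclicity, $\operatorname{tr}(e_ax^my^m)$ is then independent of $a$ for $m\ge1$. Hence $B/I_1$ is generated by the elements $\tau_m=\operatorname{tr}(x^my^m)$, $m\ge1$.

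### Step 2: a determinant

Introduce variables $c_{m,a}$ and $\kappa^k_{pq}$, where $m,p,q\ge0$. Put
$$c=\sum c_{m,a}x^me_a,\qquad K=\sum\kappa^k_{pq}\,x^pi_kj_kx^q,\qquad L=y+c-K.$$
Let $\Theta$ be $\det_VL$, with its coefficients reduced to $B$. Its dependence on $\kappa$ is linear in the products of minors of the matrices $\kappa^1,\dots,\kappa^N$, one minor from each.

Let $F$ be the span of these products, allowing empty minors. By Frobenius coordinates, $F$ has a basis indexed by $N$-tuples of partitions. Give $c_{m,a}$ the weight $-(\alpha_a+\dots+\alpha_{a+m})$ and $\kappa^k_{pq}$ the weight $-(\alpha_{a_k-q}+\dots+\alpha_{a_k+p})$. Shift the weights of $F$ so that $1\in F$ has weight $\lambda$. Then
$$\dim F_{\lambda-v}=|\tilde X^T|. \tag{4}$$

**Claim.** *$\Theta$ lies in $B\otimes(\mathbb C[c]\otimes F)_{\lambda-v}$.*

Expand the determinant in a homogeneous basis of $V$. A term consists of a permutation of the basis and a choice of a summand of $L$ for each basis vector. The summand $y$ is one step down the cycle $\mathbb Z/\ell$. Every other summand walks up along the segment that defines the weight of its variable.

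Since we have a permutation, the net number of crossings is the same for all edges of the cycle. For a term of $T$-weight zero this number is zero. So the number of down steps leaving $a$ equals the number of upward crossings into $a$. Adding the upward walks that start at $a$, we find that the segments contain $a$ exactly $v_a$ times in total. This proves the claim.

### Step 3: the coefficients of $\Theta$ span $B$

Specialize $c$ to $1+f(x)$, where $f(x)=\sum_{m\ge1}c_mx^m$, and compute in the completion for the grading. Then
$$\Theta=\Delta\cdot\prod_k\det(1-\kappa^kG^k),$$
where
$$\Delta=\det(1+y+f(x)),\qquad G^k_{qp}=j_kx^q(1+y+f(x))^{-1}x^pi_k .$$

At $f=0$ we have $G^k_{qp}=(-1)^p\sigma^k_{pq}$. The remaining terms of $G^k_{qp}$ have coefficients of higher degree in the image of $\varphi_k$. By the Cauchy–Binet and Giambelli formulas, the coefficient in $\Theta$ of the basis element of $F$ indexed by $\pi$ is
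$$\pm\,\Delta\,s_\pi\pmod{I_{|\pi|+1}}. \tag{5}$$

Modulo $I_1$ we have $\Delta=\exp\sum_m\tau_mb_m$, where $b_m$ is the coefficient of $x^my^m$ in the commutative series $\log(1+y+f(x))$. Thus $b_m$ equals $(-1)^mc_m$ plus a polynomial in $c_1,\dots,c_{m-1}$. The $b_m$ therefore freely generate $\mathbb C[c_1,c_2,\dots]$. Expanding in them shows that the coefficients of $\Delta$ span $B/I_1$.

The module $I_n/I_{n+1}$ is generated over $B/I_1$ by the $s_\pi$ with $|\pi|=n$. By (5), it is spanned by combinations of coefficients of $\Theta$. The coefficients of $\Theta$ are homogeneous, and $I_n$ lies in degrees $\ge n$. So they span $B$.

### Step 4: invariance

Let $\mathfrak n$ be the Lie algebra spanned by the paths $x^me_a$, $m\ge1$, of the cyclic quiver. It acts on a space with basis $(\epsilon_r)_{r\in\mathbb Z}$: the path $x^me_a$ sends $\epsilon_r$ to $\epsilon_{r+m}$ if $r\equiv a$, and to $0$ otherwise. This identifies $\mathfrak n$ with the positive nilpotent subalgebra of $\widehat{\mathfrak{gl}}_\ell$.

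View the $c_{m,a}$ as the coordinates of the element $C=xc$ of the completion of $\mathfrak n$. Then $\mathbb C[c]=S\mathfrak n^*$, where $\mathfrak n^*$ is the graded dual.

View $\kappa^k$ as the map $\epsilon_{a_k-q}\mapsto\sum_p\kappa^k_{pq}\epsilon_{a_k+1+p}$ from $H_-=\langle\epsilon_r:r\le a_k\rangle$ to the completion of $H_+=\langle\epsilon_r:r>a_k\rangle$. Its minors are the Plücker coordinates of its graph. Thus $F$ is the tensor product of the $N$ level-one Fock modules of $\widehat{\mathfrak{gl}}_\ell$ with charges $a_k$.

In block form for $H_-\oplus H_+$, an element $u\in\mathfrak n$ acts on these coordinates by
$$\dot C=[u,C],\qquad\dot\kappa^k=u_{++}\kappa^k-\kappa^ku_{--}+u_{+-}.$$
Take $u=x^me_a$ and put $u'=x^me_{a-1}$, so that $ux=xu'$. The formulas become
$$\dot c=u'c-cu,\qquad\dot K=u'K-Ku+\sum_k\sum_{p+q=m-1}x^pi_kj_kx^qe_a .$$
By (3), the last sum equals $yu-u'y$. Hence $\dot L=u'L-Lu$. The variation of $\det L$ is then $(\operatorname{tr}u'-\operatorname{tr}u)\det L$, which is zero by cyclicity of the trace.

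So $\Theta$ is $\mathfrak n$-invariant. By Steps 2 and 3, the map $\psi\mapsto\psi(\Theta)$ is an injection
$$B^*\hookrightarrow(S\mathfrak n^*\otimes F)^{\mathfrak n}_{\lambda-v}. \tag{6}$$

### Step 5: counting invariants

Write $\mathfrak n=\mathfrak u\oplus\mathfrak z$. Here $\mathfrak u$ is the positive nilpotent subalgebra of $\widehat{\mathfrak{sl}}_\ell$, and $\mathfrak z=\langle x^{\ell m}:m\ge1\rangle$ is central in $\mathfrak n$. The space $\mathfrak z$ is the positive half of a Heisenberg algebra acting on $F$ at nonzero level. So $F\cong S\mathfrak z^*\otimes F^{\mathfrak z}$ as weighted spaces. Moreover,
$$(S\mathfrak n^*\otimes F)^{\mathfrak n}=S\mathfrak z^*\otimes(S\mathfrak u^*\otimes F^{\mathfrak z})^{\mathfrak u}.$$

For $\ell=1$ we have $\mathfrak u=0$, so the right side of (6) has dimension $\dim F_{\lambda-v}$.

For $\ell\ge2$, the module $F^{\mathfrak z}$ is a direct sum of integrable modules $L(\lambda')$ of level $N$. Slofstra [S, §2] proves that for every dominant weight $\nu$ of $L(\lambda')$,
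$$\dim\big(S\mathfrak u^*\otimes L(\lambda')\big)^{\mathfrak u}_\nu=\dim L(\lambda')_\nu .$$
If $\nu$ is dominant but is not a weight of $L(\lambda')$, then $\nu\not\le\lambda'$ [K, Prop. 12.5], and both sides vanish.

The weights of $S\mathfrak z^*$ are multiples of the null root, and adding these preserves dominance. So the right side of (6) again has dimension $\dim F_{\lambda-v}$. With (4), this proves Proposition 4. ∎

### End of the proof of Theorem D

Theorem C and Proposition 4 give (a). For (c) we check the hypothesis of (PS2).

Let $\delta_Q=\sum_a\alpha_a$ be the null root. A point of $X$ is a semisimple module
$$A\oplus\bigoplus_aS_a^{\oplus v'_a}\oplus\bigoplus_rU_r^{\oplus n_r}.$$
Here $A$ is simple with $\dim A_\infty=1$, the $S_a$ are the vertex simples (absent if $\ell=1$), and the $U_r$ are distinct simples of dimension $\delta_Q$.

The formal Poisson neighbourhood of this point, together with its resolution, is modelled on the quiver variety of the Ext-quiver of these simples [BS, §3]. The null root is orthogonal to every $\alpha_a$. So the model is a product of

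* a symplectic vector space;
* the variety $X(v',w')$ for $Q$, where $w'_a=-(\dim A,\alpha_a)$ (absent if $\ell=1$);
* the Jordan quiver varieties $X(n_r,N)$.

The second factor is again dominant, because $-(\dim A+v',\alpha_a)=-(d,\alpha_a)\ge0$.

Each Jordan factor splits off the plane with coordinates $\operatorname{tr}x,\operatorname{tr}y$. Removing this plane changes neither $B$ nor the number of fixed points. The transverse slice is the completion at the vertex of the product of $X(v',w')$ and these reduced Jordan factors.

The inequality of Proposition 4 is preserved by products. So Theorem C gives (a) for this product. Its $HP_0$ is finite-dimensional and graded, hence unchanged by completion, and its resolution retracts onto the central fibre. Thus (PS2) applies and gives (c), and therefore (b). ∎
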